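\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\Real}{\operatorname{Re}}
\newcommand{\cP}{\mathscr P}\newcommand{\cE}{\mathscr E}
\newcommand{\cD}{\mathscr D}\newcommand{\cF}{\mathscr F}
\newcommand{\tp}{{\mathsf t}}

\title{Three-term relations and periods of Maass cusp forms on $\GL_n$}
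\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lewis and Zagier showed that Maass cusp forms for the modular group correspond
to solutions of a three-term functional equation. We prove such a
correspondence for $\GL_n(\ZZ)$ for every $n$. Maass cusp forms are in
bijection with holomorphic eigenfunctions on a tube domain of symmetric
matrices that are invariant under permutations and satisfy one three-term
equation and a cuspidality condition. For $n=3$, this condition amounts to
logarithmic growth. On singular matrices we obtain a real-analytic symmetric
function of $n$ vectors in $\RR^{n-1}$ which determines the cusp form and
satisfies
\[
 \psi(y_1,y_2,\ldots,y_n)=\psi(y_1-y_2,y_2,\ldots,y_n)+\psi(y_1,y_2-y_1,\ldots,y_n).
\]
In particular, the ternary relations of Bachmann and van Ittersum, whose
polynomial solutions all come from $\GL_2$, have analytic solutions that
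encode every Maass cusp form for $\SL_3(\ZZ)$. Hecke operators act by explicit
finite sums of nonnegative matrices.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The periods of a modular form are governed by a three-term relation in two
variables. Its ternary analogue is the system
\begin{equation}\label{eq:ternary}
 f(x,y,z)=f(y,z,x),\qquad f(x,y,z)+f(-y,x-y,z)+f(y-x,-x,z)=0.
\end{equation}
Ilin and Ono \cite{IO}, settling a conjecture of Bachmann and van Ittersum,
proved that the polynomial solutions are the sums $q(x,y)+q(y,z)+q(z,x)$ of
normalized binary period polynomials. Thus these solutions see only cusp forms
on $\GL_2$, although the substitutions belong to $\GL_3(\ZZ)$. We show that the
same relations, and their analogues in $n$ variables, describe the Maass cusp
forms on $\GL_n$ once polynomials are replaced by suitable analytic functions.

The model is the theorem of Lewis and Zagier \cite{Lewis,LZ}. It identifies the
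even Maass cusp forms for $\SL_2(\ZZ)$ of eigenvalue $s(1-s)$ with the
holomorphic functions on $\CC\setminus(-\infty,0]$ that satisfy a growth
condition and
\begin{equation}\label{eq:lewis}
 \psi(x)=\psi(x+1)+(x+1)^{-2s}\psi\Bigl(\frac{x}{x+1}\Bigr),\qquad
 \psi(x)=x^{-2s}\psi(1/x).
\end{equation}

Let $n\ge2$, $G=\GL_n(\RR)$ and $\Gamma=\GL_n(\ZZ)$. Let
$\cP\subset\Sym_n(\RR)$ be the cone of positive definite matrices. The group
$G$ acts on functions of a symmetric matrix by
$(g\cdot F)(Z)=F(g^{-1}Zg^{-\tp})$. Fix $\lambda\in\CC^n$ with
\begin{equation}\label{eq:strip}
 \lambda_1+\cdots+\lambda_n=0,\qquad |\Real\lambda_i|<\tfrac12,
\end{equation}
and put $\nu_i=(\lambda_i-\lambda_1)/2$ and $\kappa=n(n-1)/4+n\lambda_1/2$.
With $\partial=\bigl(\frac{1+\delta_{ij}}2\frac{\partial}{\partial Z_{ij}}\bigr)$,
consider the differential equations
\begin{equation}\label{eq:pde}
 \det(\partial)\bigl(\det(Z)^cF\bigr)=\det(Z)^{c-1}\prod_{i=1}^n(c+\nu_i)\,F
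 \qquad(c=0,1,\ldots,n-1).
\end{equation}
On $\cP$, they say that $F^\flat=\det^{\kappa/n}F$ is invariant under scaling
and is an eigenfunction of all invariant differential operators, with Langlands
parameter $\lambda$.

For $1\le j<n$, let $N_j$ be the group of matrices
$\tau_B=\left(\begin{smallmatrix}1_j&B\\0&1_{n-j}\end{smallmatrix}\right)$.
The \emph{constant term} of a function or distribution $u$ invariant under
$N_j\cap\Gamma$ is
\[
 c_ju=\int_{[0,1]^{j\times(n-j)}}\tau_B\cdot u\,dB.
\]
Let $S_\lambda$ be the space of $\Gamma$-invariant solutions of \eqref{eq:pde}
on $\cP$ of moderate growth with $c_1u=\cdots=c_{n-1}u=0$. The map
$u\mapsto u^\flat$ identifies $S_\lambda$ with the space of even Maass cusp
forms of parameter $\lambda$. The parameter of every Maass cusp form satisfies
\eqref{eq:strip} \cite{LRS}. For odd $n$, every Maass form for $\SL_n(\ZZ)$ is
even.

We now describe the domain that replaces the cut plane. For a nonzero closed
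convex cone $\sigma\subset\RR^n$ containing no line, put
\begin{gather*}
 m_\sigma(Q)=\min\{y^\tp Qy:\ |y|=1,\ y\perp x\text{ for some }0\ne x\in\sigma\},\\
 \Omega_\sigma=\{Q\in\Sym_n(\RR):m_\sigma(Q)>0\},\qquad
 \cD_\sigma=\Omega_\sigma+i\Sym_n(\RR).
\end{gather*}
The open convex cone $\Omega_\sigma$ contains $\cP$ and also some indefinite
matrices. Let $\cE_\lambda(\sigma)$ be the space of holomorphic solutions of
\eqref{eq:pde} on $\cD_\sigma$ such that, for some $A$,
\begin{equation}\label{eq:growth}
 |F(Z)|\le A\bigl(\|Z\|+m_\sigma(\Real Z)^{-1}\bigr)^A.
\end{equation}
Let $C=[0,\infty)^n$. Then $Q\in\Omega_C$ means that $y^\tp Qy>0$ for all
nonzero $y\notin\pm(0,\infty)^n$. Write $E_{ab}$ for the matrix units.

A \emph{period function} is an element $F\in\cE_\lambda(C)$ that is fixed by
all permutation matrices and satisfies the \emph{three-term equation}
\begin{equation}\label{eq:three}
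 F=(1+E_{12})\cdot F+(1+E_{21})\cdot F.
\end{equation}
Both terms on the right are defined on $\cD_C$, because the two matrices map
$C$ into itself. Let $\Sigma_j$ be the group of sign changes of the first $j$
coordinates, and put
\[
 F_j(Q)=\sum_{\varepsilon\in\Sigma_j}F(\varepsilon Q\varepsilon)\qquad(Q\in\cP).
\]
Lemma~\ref{lem:invariance} shows that $F_j$ is invariant under $N_j\cap\Gamma$.
We call $F$ \emph{cuspidal} if $c_jF_j=0$ for $1\le j<n$.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $\lambda$ satisfy \eqref{eq:strip}. For every period
function $F$, the function $F_{n-1}$ is $\Gamma$-invariant. The map
$F\mapsto F_{n-1}$ is an isomorphism from the space of cuspidal period
functions onto $S_\lambda$.
\end{theorem}

In the ternary case, cuspidality is a growth condition on $F$ itself. Put
$K(Q)=\|Q\|\,\|Q^{-1}\|$. We can always number the parameters so that
$\Real\lambda_1\ge0$.

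\begin{theorem}\label{thm:growth}
A period function with $F^\flat(Q)=O_\epsilon(K(Q)^\epsilon)$ on $\cP$ for all
$\epsilon>0$ is cuspidal. Conversely, if $n\le3$ and $\Real\lambda_1\ge0$, then
every cuspidal period function satisfies $F^\flat(Q)=O(\log 2K(Q))$.
\end{theorem}

The period functions with $F_{n-1}=0$ are sums of $n$ degenerate functions,
much as the polynomial solutions of \eqref{eq:ternary} are. Let $C_i$ be the
facet $x_i=0$ of $C$.

\begin{theorem}\label{thm:degenerate}
A period function $F$ satisfies $F_{n-1}=0$ if and only if
$F\in\cE_\lambda(C_1)+\cdots+\cE_\lambda(C_n)$.
\end{theorem}

The singular matrices in $\Omega_C$ are the Gram matrices of the $n$-tuples
$y_1,\ldots,y_n\in\RR^{n-1}$ whose convex hull contains the origin in its
interior. On these tuples, define
\[
 \psi(y_1,\ldots,y_n)=F\bigl((y_i\cdot y_j)_{i,j}\bigr).
\]
For $u\in S_\lambda$, we write $F_u$ for its cuspidal period function and
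$\psi_u$ for this restriction.

\begin{corollary}\label{cor:psi}
The function $\psi$ is real-analytic, symmetric, and homogeneous of degree
$-2\kappa$. It determines $F$, and it satisfies
\begin{equation}\label{eq:psi}
 \psi(y_1,y_2,\ldots,y_n)=\psi(y_1-y_2,y_2,\ldots,y_n)+\psi(y_1,y_2-y_1,\ldots,y_n).
\end{equation}
\end{corollary}

For pairwise independent $x,y,z\in\RR^2$, let
$\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the signs of $\det(y,z)$,
$\det(z,x)$ and $\det(x,y)$. The origin then lies inside the triangle with
vertices $\varepsilon_1x,\varepsilon_2y,\varepsilon_3z$.

\begin{corollary}\label{cor:ternary}
Let $n=3$ and $u\in S_\lambda$. The real-analytic function
\[
 f_u(x,y,z)=\varepsilon_1\varepsilon_2\varepsilon_3\,
 \psi_u(\varepsilon_1x,\varepsilon_2y,\varepsilon_3z)
\]
satisfies \eqref{eq:ternary} wherever all terms are defined. The map
$u\mapsto f_u$ is injective.
\end{corollary}

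The Hecke operators are given, up to normalization, by $T_mu=\sum_gg\cdot u$,
where $g\ZZ^n$ runs over the sublattices of index $m$. For each such
sublattice, subdivide $C$ into cones generated by bases of that sublattice; this
is possible by \cite[Section~2.6]{Fulton}. Writing these bases as columns gives
a finite set $\mathcal A_m$ of nonnegative integer matrices of determinant
$\pm m$. It does not depend on $\lambda$.

\begin{corollary}\label{cor:hecke}
For $u\in S_\lambda$, we have $F_{T_mu}=\sum_{g\in\mathcal A_m}g\cdot F_u$.
\end{corollary}

\begin{example}
For $n=2$, we have $\kappa=\frac12+\lambda_1$. By Corollary~\ref{cor:psi}, the
function $x\mapsto\psi(1,-x)$ satisfies \eqref{eq:lewis} with $s=\kappa$. For
$n=3$, there are seven sublattices of index two. Subdividing $C$ at the vectors
$e_a+e_b$ gives thirteen cones. Hence, if $T_2u=tu$ and $\psi=\psi_u$, then
\begin{multline*}
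 t\,\psi(x,y,z)=\psi\bigl(\tfrac{x+y-z}2,\tfrac{x-y+z}2,\tfrac{y+z-x}2\bigr)\\
 +\sum_{\mathrm{cyclic}}\Bigl(\psi\bigl(\tfrac x2,y,z\bigr)
 +\psi\bigl(\tfrac{x-y}2,y,z\bigr)+\psi\bigl(\tfrac{x-z}2,y,z\bigr)
 +\psi\bigl(\tfrac{x-y-z}2,y,z\bigr)\Bigr).
\end{multline*}
\end{example}

The Lewis--Zagier correspondence has been extended to other Fuchsian groups
\cite{DH07,Pohl,BLZ}, and its cohomological form has recently been studied for
symmetric spaces of rank one \cite{BCMP}. In higher rank, Deitmar and Hilgert
\cite{DH05} related automorphic forms to group cohomology with principal series
coefficients. We know of no earlier description by period functions for
$n\ge3$. Corollary~\ref{cor:hecke} extends the formulas of
\cite{Merel,HMM,Muhl} for $n=2$.

We treat only even forms of level one. Lewis and Zagier also derive the
holomorphic extension of $\psi$ from real-analyticity; here the extension is
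part of the definition. We do not know whether the converse in
Theorem~\ref{thm:growth} holds for $n\ge4$.

\subsection*{Method of proof}
A Maass form is the Poisson transform of a $\Gamma$-invariant distribution on
the flag manifold. We keep only the part of this distribution that lies on flags
whose line meets $C$. The three-term equation then records that the vector
$e_1+e_2$ cuts $C$ into two translates of itself. For $n=2$, cutting the
boundary distribution goes back to \cite{Bruggeman} and \cite[Chapter~II]{LZ};
see also \cite{Manin}. Cones are used in a similar way to build Shintani
cocycles \cite{Solomon,Hill}.

There are three difficulties in higher rank. The first is that a distribution
cannot in general be multiplied by the indicator function of a cone. We show
that a cuspidal distribution vanishes to infinite order along every rational
subspace, which makes the product canonical. This kind of vanishing was
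introduced by Miller and Schmid \cite{MS}.

The second is to recognize the support condition from the function $F$. A
Laplace transform shows that it is equivalent to holomorphic continuation to
$\cD_C$.

The third is uniqueness. A period function could have a part supported on the
faces of $C$, and such a part need not be visible in the constant terms $c_jF_j$.
We work with oriented flags and use the infinitesimal character to exclude
invisible constant terms. The faces are then removed one dimension at a time.

Section~\ref{sec:prelim} proves the support theorem.
Sections~\ref{sec:three} and \ref{sec:cut} treat the three-term equation and the
cutting construction. Section~\ref{sec:conclusion} proves the theorems, and
Section~\ref{sec:cor} proves the corollaries. Appendix~\ref{app:parity} contains
the argument with infinitesimal characters. The main external inputs are the
Poisson isomorphism for distributions \cite{OS,BS} and the Cayley and Gindikin
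identities \cite[Chapter~VII]{FK}. Each is stated where it is used.

\section{Analytic preliminaries}\label{sec:prelim}

We fix a model of the principal series and identify $\cE_\lambda(\sigma)$ with
a space of distributions.

\subsection{The Poisson transform}
Put $a_i=(i-1)/2-\nu_i$, so that $a_1=0$ and $\sum a_i=\kappa$. Let $D_i(Z)$ be
the determinant obtained by deleting the first $i$ rows and columns of $Z$,
with $D_n=1$. Define
\[
 p(Z)=\prod_{i=2}^nt_i^{-a_i},\qquad t_i=D_{i-1}(Z)/D_i(Z).
\]
This depends only on the lower right $(n-1)\times(n-1)$ block $Z'$. If
$\Real Z'\ge m>0$, then $\Real t_i\ge m$, since $t_i=\bar v^\tp Z'v$ for a vector
$v$ with one coordinate equal to $1$. We use principal branches.

The Cayley identity \cite[Proposition~VII.1.6]{FK} says that $p$ satisfies the
equation in \eqref{eq:pde} for every $c\in\CC$. The invariant operator
$\det^{1-c}\det(\partial)\det^c$ is a monic polynomial of degree $n$ in $c$. Its
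coefficients act on $p$ by the elementary symmetric functions of the $\nu_i$.
By the Harish-Chandra isomorphism, they generate all invariant differential
operators on $\cP$. This justifies our interpretation of \eqref{eq:pde}. It also
shows that \eqref{eq:pde} implies the same equation for all $c$ where
$\det Z\ne0$.

Let $B^+$ be the group of upper triangular $b\in G$ with $b_{11}>0$, and put
$\chi(b)=\prod|b_{ii}|^{2a_i}$. The compact manifold $\cF=G/B^+$ consists of
flags whose line is oriented. It fibers over the unit sphere $S\subset\RR^n$ by
$g\mapsto ge_1/|ge_1|$. Let
\[
 I=\{f\in C^\infty(G):f(gb)=\chi(b)f(g)\text{ for }b\in B^+\},
\]
with $G$ acting by left translation. We regard its elements as sections on
$\cF$, and we write $\|f\|_d$ for the $C^d$ norm on $\mathrm O(n)$. Functions on
$S$ act on $I$ by multiplication. A \emph{distribution} is an element of the
continuous dual $I'$. It is \emph{supported over} a cone if the image of its
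support in $S$ lies in that cone. It is \emph{even} if it is fixed by the matrix
$-1_n$, which reverses the orientation of the line.

For $Q\in\cP$, the function $p_Q(g)=p(g^{-1}Qg^{-\tp})$ lies in $I$ and is fixed
by $-1_n$. The Poisson transform
\[
 \Pi U(Q)=U(p_Q)
\]
is $G$-equivariant. We use the following theorem of Oshima and Sekiguchi
\cite{OS}; see also \cite[Theorem~12.2]{BS}.

\medskip\noindent\textbf{Poisson isomorphism.}
\emph{If $|\Real(\lambda_i-\lambda_j)|<1$ for all $i,j$, then $\Pi$ maps the even
distributions bijectively onto the solutions of \eqref{eq:pde} on $\cP$ that are
bounded by a constant times a power of $\|Q\|+\|Q^{-1}\|$.}
\medskip

In particular, for an arbitrary distribution $U$,
\begin{equation}\label{eq:kernel}
 \Pi U=0\quad\Longleftrightarrow\quad U+(-1_n)U=0.
\end{equation}

\subsection{Support and holomorphic continuation}

\begin{proposition}\label{prop:support}
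Let $\sigma$ be a nonzero closed convex cone containing no line. Then $\Pi$ is a
bijection from the distributions supported over $\sigma$ onto
$\cE_\lambda(\sigma)$.
\end{proposition}

\begin{proof}
Let $U$ be supported over $\sigma$, let $Z\in\cD_\sigma$, and put
$m=m_\sigma(\Real Z)$. For $k\in\mathrm O(n)$, the block $(k^\tp Zk)'$ is the
restriction of $Z$ to $(ke_1)^\perp$. Its real part is at least $m/2$ when
$ke_1$ is within a small multiple of $m/\|Z\|$ of $\sigma$. On this set, $p_Z$
is smooth, and each derivative is bounded by a power of $\|Z\|+m^{-1}$.
Multiplying by a cutoff at the same scale defines $U(p_Z)$. This function is
holomorphic and satisfies \eqref{eq:pde} and \eqref{eq:growth}. Since $\sigma$
and $-\sigma$ are disjoint in $S$, injectivity follows from \eqref{eq:kernel}.

Conversely, let $F\in\cE_\lambda(\sigma)$. Write $F=\Pi V$ on $\cP$, with $V$
even. Then $F(Z)=V(p_Z)$ whenever $\Real Z\in\cP$. It suffices to show that $V$
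is supported over $\sigma\cup-\sigma$, since twice its part over $\sigma$ then
has transform $F$.

\smallskip\noindent\emph{The Laplace transform.}
Let $\cP'$ be the positive definite cone of size $n-1$. Gindikin's formula
\cite[Proposition~VII.1.2]{FK} gives
\[
 p(Z)=\int_{\cP'}e^{-\tr(Z'T)}q(T)\,dT.
\]
Here $q(T)$ is a nonzero constant times $\det(T)^{-n/2}\prod_j r_j(T)^{a_{j+1}}$,
and $r_j$ is the ratio of the upper left minors of sizes $j$ and $j-1$. The
integral converges absolutely if $\Real a_{j+1}>(j-1)/2$ for all $j$, and this
holds by \eqref{eq:strip}.

For $h\in C_c^\infty(\Sym_n(\RR))$, put
$\hat h(Z)=\int h(T)e^{\tr(ZT)}dT$, with the measure normalized so that
$h(T)=\int\hat h(Q+iY)e^{-\tr((Q+iY)T)}dY$. For $Q\in\cP$, the integral
$Rh=\int\hat h(Q+iY)\,p_{Q+iY}\,dY$ converges in $I$. By Fubini's theorem,
\begin{equation}\label{eq:radon}
 Rh(k)=\int_{\cP'}h\bigl(k(0\oplus T)k^\tp\bigr)q(T)\,dT,\qquad
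 V(Rh)=\int\hat h(Q+iY)F(Q+iY)\,dY.
\end{equation}
By Cauchy's theorem and \eqref{eq:growth}, the last integral has the same value
for all $Q\in\Omega_\sigma$. Suppose that $Q_0\in\Omega_\sigma$ and that
$\tr(Q_0T)<0$ on the support of $h$. Taking $Q=tQ_0$ and letting $t\to\infty$
gives $V(Rh)=0$, since $\hat h$ decays exponentially in $t$ and $F$ grows
polynomially.

\smallskip\noindent\emph{Vanishing off the cone.}
Let $x_0\in S$ lie outside $\pm\sigma$. There is a unit vector $y_0\perp x_0$
whose inner product with every nonzero element of $\sigma$ is positive. For
small $\epsilon>0$, the matrix $Q_0=1-(1+\epsilon)y_0y_0^\tp$ lies in
$\Omega_\sigma$. Choose a positive semidefinite $T_0$ with kernel $\RR x_0$, so
close to $y_0y_0^\tp$ that $\tr(Q_0T_0)<0$. Then $V(Rh)=0$ for all $h$ supported
near $T_0$.

Choose $k_x\in\mathrm O(n)$ with $k_xe_1=x$, smoothly for $x$ near $x_0$. The
map $(x,T)\mapsto k_x(0\oplus T)k_x^\tp$ parametrizes the singular matrices near
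$T_0$. We may therefore choose $h$ with restriction $\varphi(x)h'(T)$, for
arbitrary test functions $\varphi,h'$ with small supports. Over a neighborhood
of $x_0$, we get
\[
 Rh\bigl(k_x(1\oplus k')\bigr)=\varphi(x)\int h'(T)\,q(k'^\tp Tk')\,dT
 \qquad(k'\in\mathrm O(n-1)),
\]
and the rest of $Rh$ is the antipodal copy of this. Let $V_\varphi$ be the
distribution $f\mapsto V(\varphi\otimes f)$ on the flag manifold of
$\RR^{n-1}$. As $V$ is even, the function
$T\mapsto V_\varphi(q(k'^\tp Tk'))$ vanishes on an open subset of $\cP'$. It is
real-analytic, so it vanishes identically. It is also the Poisson transform of
$V_\varphi$ for $\GL_{n-1}$, with parameter $-(\lambda_2,\ldots,\lambda_n)$ up
to a common shift. Hence $V_\varphi=0$. The products $\varphi\otimes f$ span a
dense subspace, so $V$ vanishes over a neighborhood of $x_0$.
\end{proof}

\section{The three-term equation and constant terms}\label{sec:three}

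In this section, $F$ is a period function and $U$ is the distribution supported
over $C$ with $\Pi U=F$. The uniqueness in Proposition~\ref{prop:support} shows
that $U$ is fixed by permutation matrices and that
\begin{equation}\label{eq:Uthree}
 U=(1+E_{ab})U+(1+E_{ba})U\qquad(a\ne b).
\end{equation}
For $1\le j\le n$, put $U_j=\sum_{\varepsilon\in\Sigma_j}\varepsilon U$. It is
supported over $\sigma_j=\{x:x_i\ge0\text{ for }i>j\}$, and $\Pi U_j=F_j$. The
distribution $U_n$ is even, and $\Pi U_n=2F_{n-1}$.

\begin{lemma}\label{lem:invariance}
The distribution $U_j$ is fixed by all integer matrices
$\left(\begin{smallmatrix}A&B\\0&1\end{smallmatrix}\right)$ with
$A\in\GL_j(\ZZ)$. In particular, $U_n$ is $\Gamma$-invariant.
\end{lemma}

\begin{proof}
These matrices are generated by $\Sigma_j$ and the matrices $t=1+E_{ab}$ with
$a\le j$ and $b\ne a$. Put $t'=1+E_{ba}$. Let $e$ change the sign of the $a$th
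coordinate, and let $w$ interchange $e_a$ and $e_b$. We have $tet=e$ and
$tet'=t'w$. Applying $te$ to \eqref{eq:Uthree} gives $teU=eU+t'U$. Therefore,
\[
 t(U+eU)=tU+t'U+eU=U+eU.
\]
Now $U_j$ is a sum of translates $\varepsilon(U+eU)$ by sign matrices. Each is
fixed by $\varepsilon t\varepsilon=t^{\pm1}$.
\end{proof}

By \eqref{eq:kernel}, the condition $c_jF_j=0$ controls only the even part of
$c_jU_j$. The next lemma, proved in Appendix~\ref{app:parity}, takes care of the
rest. Put $L_j=\RR e_1+\cdots+\RR e_j$ and $r_j=\diag(1_j,-1_{n-j})$.

\begin{lemma}\label{lem:parity}
Let $1\le j<n$. If a distribution $D$ is fixed by $N_j$, is supported over
$L_j$, and satisfies $r_jD=-D$, then $D=0$.
\end{lemma}

\begin{proposition}\label{prop:constant}
If $F$ is cuspidal, then $c_jU_j=0$ for $1\le j<n$.
\end{proposition}

\begin{proof}
The distribution $D=c_jU_j$ is fixed by $N_j$ and supported over $\sigma_j$.
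Since $\Pi D=c_jF_j=0$, we have $(-1_n)D=-D$. Thus $D$ is supported over
$\sigma_j\cap-\sigma_j=L_j$. The matrix $-r_j$ belongs to $\Sigma_j$ and
normalizes $N_j\cap\Gamma$, so it fixes $D$. Hence $r_jD=-D$, and
Lemma~\ref{lem:parity} applies.
\end{proof}

\section{Cutting along rational cones}\label{sec:cut}

We show that vanishing constant terms force vanishing to infinite order along
rational subspaces. This is used both to construct period functions and to
prove their uniqueness.

For $\theta\in C^\infty(S)$, let $\|\theta\|_{d,\delta}$ be the maximum over
$l\le d$ of $\delta^l$ times the supremum of its derivatives of order $l$. A
distribution $V$ is \emph{flat} along a closed cone $X$ if, for every $M$, there
are $d$ and $A$ such that
\begin{equation}\label{eq:flat}
 |V(\theta f)|\le A\,\delta^M\|\theta\|_{d,\delta}\|f\|_d
\end{equation}
for all $f\in I$, all $0<\delta\le1$, and all $\theta$ supported within distance
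$\delta$ of $X\cap S$. If $V$ is flat along $X$, then $gV$ is flat along $gX$.
A partition of unity at scale $\delta$ shows that flatness along finitely many
cones implies flatness along their union.

\subsection{Rescaling and rapid decay}
Put $s_\delta=\diag(\delta^{-1},1,\ldots,1)$. The matrices
$h(\xi,k')=\left(\begin{smallmatrix}1&0\\\xi&k'\end{smallmatrix}\right)$, with
$\xi\in\RR^{n-1}$ and $k'\in\mathrm O(n-1)$, parametrize the flags over the
hemisphere $x_1>0$. Since
$s_\delta h(\xi,k')=h(\delta\xi,k')s_\delta$ and $\chi(s_\delta)=1$, we have
\[
 (s_\delta^{-1}f)(h(\xi,k'))=f(h(\delta\xi,k')).
\]
Thus $s_\delta$ rescales the base and does not move the fiber. Let $L$ be a
proper subspace, let $\delta$ be small, and let $\theta$ be supported within
$\delta$ of $L\cap S$. Cover this neighborhood by caps of radius $3\delta$
centered on $L\cap S$. A partition of unity gives a sum of $O(\delta^{2-n})$
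terms
\begin{equation}\label{eq:caps}
 \theta f=\sum_\alpha k_\alpha s_\delta w_\alpha,\qquad
 k_\alpha\in\mathrm O(n),\quad k_\alpha e_1\in L,\quad
 \|w_\alpha\|_d\ll_d\|\theta\|_{d,\delta}\|f\|_d.
\end{equation}
The implied constants do not depend on $L$.

For a rational subspace $L'$, let $N_{L'}$ be the group acting trivially on
$L'$ and on $\RR^n/L'$.

\begin{lemma}\label{lem:flat}
Let $L$ be a proper rational subspace. Suppose that, for every nonzero rational
$L'\subset L$, the distribution $V$ is fixed by $N_{L'}\cap\Gamma$ and has
average zero over $N_{L'}/(N_{L'}\cap\Gamma)$. Then $V$ is flat along $L$.
\end{lemma}

\begin{proof}
Let $j=\dim L$, and let $g=ks_\delta$ with $k\in\mathrm O(n)$ and $ke_1\in L$.
By \eqref{eq:caps}, it suffices to show that, for every $M$, there is $d$ with
$|V(gw)|\ll\delta^M\|w\|_d$ uniformly in $k$ and $\delta$. Since $V$ has finite
order, we have to begin with
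\begin{equation}\label{eq:trivial}
 |V(gw)|\ll\delta^{-A}\|w\|_{d_0}
\end{equation}
for some fixed $A$ and $d_0$.

\smallskip\noindent\emph{A gap in the lattice.}
Give $\RR^n$ the norm $|g^{-1}v|$. It contracts one direction in $L$ by the
factor $\delta$ and induces the standard norm on $\RR^n/L$. Choose a reduced
basis $v_1,\ldots,v_j$ of $L\cap\ZZ^n$. Its Gram--Schmidt lengths satisfy
\[
 \ell_1\ll\ell_2\ll\cdots\ll\ell_j\ll1,\qquad \ell_1\cdots\ell_j\asymp\delta.
\]
Complete it by lifts of a fixed basis of $\ZZ^n/(L\cap\ZZ^n)$, and size-reduce.
Then $\ell_{j+1},\ldots,\ell_n\asymp1$, and the matrix
$\gamma=(v_1,\ldots,v_n)\in\Gamma$ satisfies
\[
 g^{-1}\gamma=k_1\diag(\ell_1,\ldots,\ell_n)\,b,
\]
with $k_1$ orthogonal and $b$ upper unipotent and bounded. Since
$\ell_1/\ell_{j+1}\ll\delta^{1/j}$, there is an index $i\le j$ with
$\ell_i/\ell_{i+1}\ll\delta^{1/j^2}$. Hence
$\ell_\alpha/\ell_\beta\ll\delta^{1/j^2}$ whenever $\alpha\le i<\beta$.

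Let $L'$ be spanned by $v_1,\ldots,v_i$. The matrices
$X_{\alpha\beta}=\gamma E_{\alpha\beta}\gamma^{-1}$, for $\alpha\le i<\beta$,
form a basis of the lattice $\log(N_{L'}\cap\Gamma)$. The preceding estimates
show that $Y_{\alpha\beta}=g^{-1}X_{\alpha\beta}g$ has norm
$O(\delta^{1/j^2})$.

\smallskip\noindent\emph{Decay.}
The function
\[
 \phi(t)=V\Bigl(\exp\bigl(\textstyle\sum t_{\alpha\beta}X_{\alpha\beta}\bigr)gw\Bigr)
 =V\Bigl(g\exp\bigl(\textstyle\sum t_{\alpha\beta}Y_{\alpha\beta}\bigr)w\Bigr)
\]
has period one in each variable and has mean zero. For each $l\ge1$, the value
$|\phi(0)|$ is therefore at most a constant times the supremum of the $l$th
derivatives of $\phi$ on the unit cube. The second exponential stays in a fixed
compact set on this cube. By \eqref{eq:trivial}, we obtain
\[
 |V(gw)|\ll\delta^{l/j^2-A}\|w\|_{d_0+l}.
\]
Taking $l$ large proves the lemma.
\end{proof}

\subsection{Restriction to a cone}
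Let $\sigma$ be a rational polyhedral cone of dimension $n$, possibly containing
lines. A \emph{system of cutoffs} for $\sigma$ is a family
$\eta_\delta\in C^\infty(S)$ such that each $\|\eta_\delta\|_{d,\delta}$ is
bounded in $\delta$, and $\eta_\delta$ equals the indicator function of $\sigma$
outside an $O(\delta)$-neighborhood of finitely many fixed rational hyperplanes.

\begin{proposition}\label{prop:cut}
Let $V$ be flat along all rational hyperplanes. The limit
$V_\sigma=\lim_{\delta\to0}\eta_\delta V$ exists, is independent of the cutoffs,
and is supported over $\sigma$. It is additive under finite subdivisions of
$\sigma$, and it satisfies $V_{\RR^n}=V$ and $g(V_\sigma)=(gV)_{g\sigma}$ for
$g\in\GL_n(\QQ)$. Moreover,
\begin{equation}\label{eq:rate}
 |V_\sigma(f)-V(\eta_\delta f)|\ll\delta\|f\|_d
\end{equation}
for some $d$, uniformly over systems of cutoffs with the same hyperplanes and
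bounds.
\end{proposition}

\begin{proof}
If $\eta,\eta'$ are two systems and $\delta/2\le\delta'\le\delta$, then
$\eta_\delta-\eta'_{\delta'}$ is supported within $O(\delta)$ of the hyperplanes.
By \eqref{eq:flat}, we have $V((\eta_\delta-\eta'_{\delta'})f)=O(\delta\|f\|_d)$.
Summing over dyadic scales gives existence, independence and \eqref{eq:rate}.
We may take $\eta_\delta$ supported in $\sigma$, which gives the support
assertion. A sum of systems for the pieces of a subdivision is a system for
$\sigma$. A translate by $g$ of a system for $\sigma$ is a system for $g\sigma$.
Finally, the constant function $1$ is a system for $\RR^n$.
\end{proof}

\section{Conclusion of the proof}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:invariance} shows that $F_{n-1}$ is $\Gamma$-invariant. It has
moderate growth by \eqref{eq:growth}. For each $j<n$, it is a sum of translates
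of $F_j$ by sign matrices, and these normalize $N_j\cap\Gamma$. Thus
$F_{n-1}\in S_\lambda$ when $F$ is cuspidal.

\smallskip\noindent\emph{Surjectivity.}
Let $u\in S_\lambda$, and let $V$ be the even distribution with $\Pi V=2u$. By
the Poisson isomorphism, $V$ is $\Gamma$-invariant and $c_jV=0$ for all $j$.
Every nonzero proper rational subspace is a $\Gamma$-translate of some $L_j$.
By Lemma~\ref{lem:flat}, $V$ is flat along all rational hyperplanes. Put
\begin{equation}\label{eq:inverse}
 U=V_C,\qquad F=\Pi U.
\end{equation}
Then $F\in\cE_\lambda(C)$ by Proposition~\ref{prop:support}. Permutations
preserve $C$, and $C$ is subdivided into $(1+E_{12})C$ and $(1+E_{21})C$.
Proposition~\ref{prop:cut} therefore shows that $F$ is a period function. It
also gives $U_j=V_{\sigma_j}$. In particular, $U_n=V$ and $F_{n-1}=u$.

It remains to check that $F$ is cuspidal. Choose cutoffs $\eta_\delta$ for
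$\sigma_j$ relative to the hyperplanes $x_i=0$ with $i>j$. The group $N_j$
preserves $\sigma_j$ and each of these hyperplanes. For $\tau$ in a compact
subset of $N_j$, the functions $\eta_\delta\circ\tau$ are thus systems of
cutoffs with uniform bounds. By \eqref{eq:rate}, we have
$\tau U_j=\lim\eta_\delta\,(\tau V)$ uniformly in $\tau$, on each section.
Integration gives
\[
 c_jU_j=\lim_{\delta\to0}\eta_\delta\,c_jV=0.
\]

\smallskip\noindent\emph{Injectivity.}
Let $F=\Pi U$ be cuspidal with $F_{n-1}=0$, so that $U_n=0$. We first show that
$U_j$ is flat along $L_j$ for $j<n$. For $i\le j$, the distribution $U_j$ is a
sum of translates of $U_i$ by sign matrices. Hence $c_iU_j=0$ by
Proposition~\ref{prop:constant}. Every nonzero rational subspace of $L_j$ is a
translate of some $L_i$ under $\GL_j(\ZZ)$, and this group fixes $U_j$ by
Lemma~\ref{lem:invariance}. Thus Lemma~\ref{lem:flat} applies.

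We now prove, by descending induction on $j$, that $U$ vanishes over a
neighborhood of every $x\in C\cap S$ with exactly $j$ nonzero coordinates. By
symmetry, assume that $x_1,\ldots,x_j>0$. For $1\ne\varepsilon\in\Sigma_j$, the
cone $\varepsilon C$ does not contain $x$. Hence $U=U_j$ near $x$. This settles
the case $j=n$.

For $j<n$, the induction hypothesis shows that $U$ is supported over $L_j$ near
$x$. Choose $\theta_\delta$ equal to one near $L_j\cap S$, supported within
$\delta$ of it, and with each $\|\theta_\delta\|_{d,\delta}$ bounded. If $f$ is
supported over a small neighborhood of $x$, then
\[
 U(f)=U_j(\theta_\delta f)=O(\delta).
\]
Thus $U(f)=0$. It follows that $U=0$ and $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Suppose that $F^\flat=O_\epsilon(K^\epsilon)$. The same bound holds for
$\phi=(c_jF_j)^\flat$, which is an $N_j$-invariant eigenfunction. Put
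$b_t=\diag(e^t1_j,1_{n-j})$. The center of the enveloping algebra acts on
$N_j$-invariant functions through the Harish-Chandra homomorphism to the Levi
subgroup. Hence $t\mapsto\phi(b_tQb_t)$ is an exponential polynomial whose
exponents are among
\[
 \frac{j(n-j)}2+\sum_{i\in J}\lambda_i,\qquad J\subset\{1,\ldots,n\},\quad|J|=j.
\]
By \eqref{eq:strip}, we have $|\Real\sum_{i\in J}\lambda_i|<\min(j,n-j)/2$, so
all exponents have positive real part. The bound $O_\epsilon(e^{\epsilon t})$ as
$t\to+\infty$ forces $\phi=0$.

Conversely, let $F$ be given by \eqref{eq:inverse}. For $w\in I$, the function
$h\mapsto|\det h|^{2\kappa/n}V(hw)$ on $G$ is invariant under $\Gamma$ and the
center, has uniform moderate growth, and has vanishing constant terms. Such
functions are bounded \cite[Section~I.2]{MW}. By the Banach--Steinhaus theorem,
there is $d$ with
\begin{equation}\label{eq:bounded}
 |V(hw)|\ll|\det h|^{-2\Real\kappa/n}\|w\|_d\qquad(h\in G,\ w\in I).
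\end{equation}
Write $Q=gg^\tp$. By homogeneity, we may assume that $|\det g|=1$. Let
$l_1,\ldots,l_n$ be the linear forms of norm one that define $g^{-1}C$. Put
$\eta_\delta=\prod_i\rho(l_i/\delta)$, where $\rho$ is smooth, vanishes on
$(-\infty,0]$, and equals one on $[1,\infty)$. With $p_1$ denoting $p_Q$ at the
identity matrix, Proposition~\ref{prop:cut} gives
\[
 F(Q)=V\bigl(g(\eta_1p_1)\bigr)+\sum_{\delta=1,\,1/2,\,1/4,\ldots}R_\delta,\qquad
 R_\delta=V\bigl(g((\eta_{\delta/2}-\eta_\delta)p_1)\bigr).
\]
The first term is $O(1)$ by \eqref{eq:bounded}. The function
$\eta_{\delta/2}-\eta_\delta$ is supported within $O(\delta)$ of $n$ hyperplanes.
Apply \eqref{eq:caps}, and then \eqref{eq:bounded} with
$h=gk_\alpha s_\delta$. Uniformly in $g$, we get
\[
 R_\delta\ll\delta^{2-n}\,\delta^{(n-1)/2+\Real\lambda_1}\ll1,
\]
since $n\le3$ and $\Real\lambda_1\ge0$.

On the other hand, translation by $g$ changes distances and $C^d$ norms by at
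most a power of $K(Q)$ for each $d$. Flatness of $V$ along the coordinate
hyperplanes, with $M=1$, gives a constant $A$ such that
$R_\delta\ll\delta K(Q)^A$ for $\delta\le(2K(Q))^{-A}$. These terms sum to
$O(1)$. There are $O(\log2K(Q))$ other terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degenerate}]
Write $F=\Pi U$ with $U$ supported over $C$. If $F_{n-1}=0$, then $U_n=0$. Since
$U=U_n$ over the interior of $C$, it follows that $U$ is supported over
$\partial C$. A distribution supported on a finite union of compact semianalytic
sets is a sum of distributions supported on the individual sets, by the theorem
of {\L}ojasiewicz \cite[Chapters~IV and VII]{Malgrange}. Thus $U$ is a sum of
distributions supported over the $C_i$. Proposition~\ref{prop:support} gives
$F\in\sum_i\cE_\lambda(C_i)$.

Conversely, such a decomposition and Proposition~\ref{prop:support} show that
$U$ is supported over $\partial C$. Then $U_n$ is $\Gamma$-invariant and
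supported over the coordinate hyperplanes. Every nonzero vector has a
$\Gamma$-translate with no zero coordinate. Hence $U_n=0$ and $F_{n-1}=0$.
\end{proof}

\section{Simplices, ternary relations, and Hecke operators}\label{sec:cor}

We restrict period functions to singular matrices and prove the three
corollaries.

\begin{proof}[Proof of Corollary~\ref{cor:psi}]
Let $Y$ be the matrix with rows $y_1,\ldots,y_n$. The matrix $YY^\tp$ is
semidefinite, and its kernel is spanned by a vector with positive coordinates.
Hence it lies in $\Omega_C$, and $\psi$ is real-analytic. Conversely, a singular
matrix in $\Omega_C$ is positive on a hyperplane, so it is semidefinite of rank
$n-1$. Its kernel meets $(0,\infty)^n$, so it has the form $YY^\tp$.

The function $F$ is homogeneous of degree $-\kappa$, as $p$ is. Acting on $F$ by
$g$ replaces $Y$ by $g^{-1}Y$. This gives the homogeneity and symmetry of
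$\psi$, and it turns \eqref{eq:three} into \eqref{eq:psi}.

Suppose that $\psi=0$ and $F\ne0$. Near a point $YY^\tp$, the determinant is a
local coordinate. Since $F$ vanishes at the real points of $\det Z=0$, we can
write $F=\det(Z)^kH$, where $k\ge1$ and $H$ is holomorphic and not divisible by
$\det Z$. Equation~\eqref{eq:pde} with $c=-k$ gives
\[
 \det(Z)\,\det(\partial)H=\prod_{i=1}^n(\nu_i-k)\,H.
\]
The product is nonzero because $|\Real\nu_i|<1/2$. Thus $\det Z$ divides $H$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ternary}]
Write $f=f_u$ and $\psi=\psi_u$. Injectivity follows from
Theorem~\ref{thm:main} and Corollary~\ref{cor:psi}. Cyclic invariance follows
from the symmetry of $\psi$. Since $\psi$ is invariant under $\mathrm O(2)$, the
function $f$ is even in each variable and changes sign under a reflection of the
plane.

Put $v_1=x$, $v_2=-y$ and $v_3=y-x$. These vectors sum to zero, and the second
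relation in \eqref{eq:ternary} becomes
\[
 f(v_1,v_2,z)+f(v_2,v_3,z)+f(v_3,v_1,z)=0.
\]
After a reflection, we may assume that the common value of $\det(v_1,v_2)$,
$\det(v_2,v_3)$ and $\det(v_3,v_1)$ is positive. The three numbers $\det(z,v_i)$
sum to zero. Changing the sign of $z$ and rotating the indices if necessary, we
may assume that their signs are $+,+,-$. The three terms are then
\[
 -\psi(-v_1,v_2,z),\qquad\psi(v_2,v_3,z),\qquad\psi(-v_3,-v_1,z).
\]
Their sum is zero by symmetry and \eqref{eq:psi}, with $y_1=-v_1$ and $y_2=v_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hecke}]
Let $V$ be the even distribution with $\Pi V=2u$. The corresponding distribution
for $T_mu$ is $\sum_ggV$, and each $gV$ is flat along all rational hyperplanes.
Let $g_1,\ldots,g_l\in\mathcal A_m$ be the chosen bases of $g\ZZ^n$. They lie in
$g\Gamma$, so $g_iV=gV$. Proposition~\ref{prop:cut} gives
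\[
 (gV)_C=\sum_i(g_iV)_{g_iC}=\sum_ig_i(V_C).
\]
Summing over $g$ and using \eqref{eq:inverse} proves the formula.
\end{proof}

\appendix
\section{The parity of an invariant distribution}\label{app:parity}

We prove Lemma~\ref{lem:parity} using the filtration of distributions by
transversal order \cite{KV}. Write $N=N_j$ and $r=r_j$. Let $P=MN$ be the
stabilizer of $L_j$, with $M=\GL_j(\RR)\times\GL_{n-j}(\RR)$. Gothic letters
denote Lie algebras. The infinitesimal character of $I'$ is an $n$-tuple
$\lambda'$ that differs from $\pm\lambda$ by a multiple of $(1,\ldots,1)$. In
particular,
\begin{equation}\label{eq:gap}
 |\Real(\lambda'_a-\lambda'_b)|<1\qquad\text{for all }a,b.
\end{equation}

Suppose that $D\ne0$. The group $P$ has finitely many orbits on $\cF$. Choose an
orbit $O$ of maximal dimension among those that meet the support of $D$. Since
$O$ lies over $L_j$, it is the orbit of $wB^+$ for a permutation matrix $w$ with
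$we_1\in L_j$. Put $H=P\cap wB^+w^{-1}$. There is a $P$-stable open set in which
$O$ is closed and on which $D$ is nonzero and supported on $O$.

\smallskip\noindent\emph{The leading symbol.}
Filter the distributions on this open set that are supported on $O$ by their
transversal order $d$. The $d$th quotient consists of distribution sections of a
homogeneous bundle on $O=P/H$. Its fiber is a character of $H$ times
\[
 \Sym^d\bigl(\mathfrak g/(\mathfrak p+w\mathfrak bw^{-1})\bigr).
\]
As $H$ is triangular, we can refine the filtration so that its quotients come
from line bundles. These are indexed by the weights $\mu$ of the symmetric
powers. Each $\mu$ is a sum of $d$ roots $e_a-e_b$ with $b\le j<a$. Thus $\mu$ is
an integer vector, and $\mu=0$ only when $d=0$.

The distribution $D$ has finite order, so it has a nonzero leading symbol in one
of these quotients. This symbol is $N$-invariant. The fibers of the map
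$O\to M/(M\cap H)$ are $N$-orbits, so the symbol is constant along them. It is
therefore a distribution vector in a principal series of $M$. With the usual
normalization by the modulus character of $P$, this principal series has
infinitesimal character $w\lambda'+\mu$. The symbol map commutes with $M$.

\smallskip\noindent\emph{The order is odd.}
The element $r$ is central in $M$. It belongs to $H$ because it fixes $we_1$. It
acts by $-1$ on $\mathfrak g/\mathfrak p$, and it acts trivially on $\chi$ and on
densities. Hence it multiplies the symbol by $(-1)^d$. Since $rD=-D$, the order
$d$ is odd.

\smallskip\noindent\emph{The order is zero.}
The center of $U(\mathfrak g)$ acts on $N$-invariant vectors through the
Harish-Chandra homomorphism into the center of $U(\mathfrak m)$. Applying the
symbol map shows that $w\lambda'+\mu$ and $\lambda'$ give the same infinitesimal
character of $G$. Thus $w\lambda'+\mu$ is a permutation of $\lambda'$. Every
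coordinate of $\mu$ is then an integer of the form $\lambda'_a-\lambda'_b$. By
\eqref{eq:gap}, we have $\mu=0$ and $d=0$. This contradiction proves
Lemma~\ref{lem:parity}.\qed

\begin{thebibliography}{99}
\bibitem{BS} E. van den Ban and H. Schlichtkrull, \emph{Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces}, J. Reine Angew. Math. \textbf{380} (1987).
\bibitem{Bruggeman} R. Bruggeman, \emph{Automorphic forms, hyperfunction cohomology, and period functions}, J. Reine Angew. Math. \textbf{492} (1997).
\bibitem{BCMP} R. Bruggeman, Y. Choie, R. Miatello, and A. Pohl, \emph{Cusp forms and parabolic cohomology classes for symmetric spaces of rank one}, arXiv:2605.02599.
\bibitem{BLZ} R. Bruggeman, J. Lewis, and D. Zagier, \emph{Period functions for Maass wave forms and cohomology}, Mem. Amer. Math. Soc. \textbf{237} (2015).
\bibitem{DH05} A. Deitmar and J. Hilgert, \emph{Cohomology of arithmetic groups with infinite dimensional coefficient spaces}, Doc. Math. \textbf{10} (2005).
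\bibitem{DH07} A. Deitmar and J. Hilgert, \emph{A Lewis correspondence for submodular groups}, Forum Math. \textbf{19} (2007).
\bibitem{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.
\bibitem{Fulton} W. Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.
\bibitem{HMM} J. Hilgert, D. Mayer, and H. Movasati, \emph{Transfer operators for $\Gamma_0(n)$ and the Hecke operators for the period functions of $\mathrm{PSL}(2,\ZZ)$}, Math. Proc. Cambridge Philos. Soc. \textbf{139} (2005).
\bibitem{Hill} R. Hill, \emph{Shintani cocycles on $\GL_n$}, arXiv:0708.0114.
\bibitem{IO} V. Ilin and K. Ono, \emph{Ternary polynomial relations and periods of cusp forms}, arXiv preprint, October 2026.
\bibitem{KV} J. Kolk and V. Varadarajan, \emph{On the transverse symbol of vectorial distributions and some applications to harmonic analysis}, Indag. Math. \textbf{7} (1996).
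\bibitem{Lewis} J. Lewis, \emph{Spaces of holomorphic functions equivalent to the even Maass cusp forms}, Invent. Math. \textbf{127} (1997).
\bibitem{LZ} J. Lewis and D. Zagier, \emph{Period functions for Maass wave forms. I}, Ann. of Math. \textbf{153} (2001), 191--258.
\bibitem{LRS} W. Luo, Z. Rudnick, and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. \textbf{66}, Part 2, 1999.
\bibitem{Malgrange} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford University Press, 1966.
\bibitem{Manin} Yu. Manin, \emph{Remarks on modular symbols for Maass wave forms}, arXiv:0803.3270.
\bibitem{Merel} L. Merel, \emph{Universal Fourier expansions of modular forms}, Lecture Notes in Math. \textbf{1585}, Springer, 1994.
\bibitem{MS} S. Miller and W. Schmid, \emph{Distributions and analytic continuation of Dirichlet series}, J. Funct. Anal. \textbf{214} (2004).
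\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem{Muhl} T. M\"uhlenbruch, \emph{Hecke operators on period functions for the full modular group}, arXiv:math/0407081.
\bibitem{OS} T. Oshima and J. Sekiguchi, \emph{Eigenspaces of invariant differential operators on an affine symmetric space}, Invent. Math. \textbf{57} (1980).
\bibitem{Pohl} A. Pohl, \emph{A dynamical approach to Maass cusp forms}, arXiv:1208.6178.
\bibitem{Solomon} D. Solomon, \emph{Algebraic properties of Shintani's generating functions: Dedekind sums and cocycles on $\mathrm{PGL}_2(\QQ)$}, Compositio Math. \textbf{112} (1998).
\end{thebibliography}

\end{document}
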